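\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\def\Gr{{\rm Gr}}
\def\ind{\mathop{\rm ind}}
\def\mult{\mathop{\rm mult}\nolimits}
\def\Res{\mathop{\rm Res}\nolimits}
\def\Re{\mathop{\rm Re}}
\def\tr{\mathop{\rm tr}}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\noindent
{\Large {\bf Real zeros of tau-functions of the KP hierarchy}}
\vskip 9 mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
We prove that the number of real zeros of a real tau-function is conserved by all flows of the KP-I hierarchy, find all nonsingular rational, soliton and algebro-geometric solutions, and show that every nonsingular solution in the Segal--Wilson class is a limit of rational ones.
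\end{abstract}

\section{Introduction}
M. Sato \cite{S} discovered that the solutions of the KP hierarchy are encoded by tau-functions $\tau(t)$, $t=(t_1,t_2,\ldots)$, and that these are parametrized by an infinite Grassmannian. Its analytic version, due to G. Segal and G. Wilson \cite{SW}, contains the polynomial tau-functions, the solitons, the theta functions of curves and many solutions of infinite genus. V. Kac and J. van de Leur described the polynomial tau-functions cell by cell, as determinants (for KP, \cite{KL1}) and Pfaffians (for BKP and DKP, \cite{KL2}) built from elementary Schur polynomials with shifted arguments.

If $t_1=x$ and $t_2=iy$, then $u=2\partial_x^2\log\tau$ solves the KP-I equation
\begin{equation}
\label{KP1}
(4u_{t_3}-6uu_x-u_{xxx})_x+3u_{yy}=0 .
\end{equation}
Such a solution describes a wave only if it is real and has no real poles, so one wants to know which tau-functions are real and have no real zeros. For theta functions of smooth curves this was settled by B. Dubrovin and S. Natanzon \cite{DN}. For the KdV reduction, global regularity was obtained by V. Marchenko \cite{M} and S. Kotani \cite{Ko}. For line solitons of the other real form, KP-II, the answer is due to Y. Kodama and L. Williams \cite{KW}.

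The nonsingular rational solutions of (\ref{KP1}), called lumps, first appeared in \cite{MZ}. Larger families, and related solutions on singular rational curves, were constructed in \cite{DMKM}, \cite{P}, \cite{ACTV}, \cite{LGZZ}, \cite{CZ}, and the travelling lumps were classified in \cite{LWY}. As far as we know, it has remained open whether these constructions give all lumps, and no criterion was available for general singular curves or for infinite genus.

Here we solve the problem for the whole Segal--Wilson Grassmannian. We show that a real tau-function has the same number of zeros on every real line parallel to the $x$-axis, and that this number is the negative index of an explicit Hermitian form (Theorem \ref{main}). In particular, a solution of (\ref{KP1}) in this class which is nonsingular on one line at one moment is nonsingular everywhere and forever. The idea of counting real poles by negative squares comes from the work of P. Grinevich and S. Novikov \cite{GN} on singular finite-gap solutions of KdV. Our proof combines the Gelfand--Levitan kernel, the classical argument of the Morse index theorem, and the Paley--Wiener theorem.

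We then count the real zeros in each Schubert cell of polynomial tau-functions (Theorem \ref{cells}), extend the Dubrovin--Natanzon criterion for KP-I to curves with arbitrary singularities (Theorem \ref{curves}), and find all lumps (Theorem \ref{lumps}). Finally we prove that every nonsingular solution in the Segal--Wilson class, of finite or infinite genus, is a limit of lumps (Theorem \ref{dense}).

Note that the conservation law is special to KP-I and its reductions. The BKP tau-function $t_1^3/6-t_1+t_3$ from \cite{KL2} has one or three real zeros in $t_1$, depending on $t_3$.

\section{The Grassmannian and its real points}
We recall what we need from \cite{SW}, \S\S 2, 3, 8. Fix $R>0$, let $S$ be the circle $|z|=R$, and let $H=L^2(S)$. Denote by $H_+$ and $H_-$ the closed spans of the $z^n$ with $n\ge0$ and $n<0$, and write $f=f_++f_-$ accordingly. The Grassmannian $\Gr$ consists of the closed subspaces $W\subset H$ whose projection to $H_+$ is Fredholm of index $0$ and whose projection to $H_-$ is Hilbert--Schmidt.

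Let $t$ have finitely many nonzero entries, and put
\[
\xi(t,z)=\sum_{n\ge1} t_nz^n,\qquad g_t=e^{\xi(t,z)},\qquad e_1=(1,0,0,\ldots).
\]
Every $W\in \Gr$ has a tau-function $\tau_W$, defined up to a constant factor. If $W\cap H_-=0$, then $W$ is the graph of a Hilbert--Schmidt operator $A:H_+\to H_-$, and
\begin{equation}
\label{tau}
\tau_W(t)=\det(1+AB_t),\qquad B_th=g_t\,(g_t^{-1}h)_+\quad (h\in H_-).
\end{equation}
The function $\tau_W$ is entire, it determines $W$, and $\tau_W(xe_1)$ is not identically zero. Replacing $W$ by $g_s^{-1}W$ replaces $\tau_W(t)$ by $\tau_W(t+s)$. Replacing $W$ by $\gamma W$, where $\gamma$ is holomorphic and nonzero for $R\le|z|\le\infty$, multiplies $\tau_W$ by the exponential of a linear form, and does not change $u$. One may increase $R$ without changing $\tau_W$.

Let $\mult_t\tau$ be the least order of a partial derivative of $\tau$, in all the variables, which does not vanish at $t$. Then
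\begin{equation}
\label{mult}
\mult_t\tau_W=\dim(W\cap g_tH_-).
\end{equation}
To see this, assume that $t=0$. By \cite{SW}, \S 8, $\tau_W$ is a series in Schur polynomials $s_\mu$ with $\mu\supseteq\lambda$, in which $s_\lambda$ occurs, and $\dim(W\cap H_-)$ is the number $d(\lambda)$ of diagonal boxes of $\lambda$. By Giambelli's formula, the part of lowest degree of $s_\mu$, for $\mu=(a_1,\ldots|\,b_1,\ldots)$, is $\pm\det(t_{a_j+b_k+1})\neq0$, of degree $d(\mu)$. The terms with $\mu\ne\lambda$ have larger weight and cannot cancel that of $s_\lambda$. This gives (\ref{mult}).

We call $t$ {\it real} if $t_n\in i^{\,n-1}\mathbb{R}$ for all $n$. Put $f^\dagger(z)=\overline{f(-\bar z)}$, so that $g_tg_t^\dagger=1$ for real $t$. Let $S_+$ and $S_-$ be the right and left halves of $S$, oriented counterclockwise, and define
\[
[f,f']=\frac1{2\pi i}\oint_S f f'^\dagger dz,\qquad
q(f,f')=\frac1{4\pi i}\left(\int_{S_+}-\int_{S_-}\right) f f'^\dagger dz .
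\]
The first form is skew-Hermitian and the second is Hermitian. Both are bounded, and both are invariant under multiplication by any function $\gamma$ with $\gamma\gamma^\dagger=1$. The spaces $H_\pm$ are isotropic for $[\,,]$ and dual to each other.

We call $W$ {\it real} if it equals its annihilator with respect to $[\,,]$. This is equivalent to $\tau_W(t)$ being real for real $t$, up to a constant factor. Indeed, after a real shift in $x$ we may use (\ref{tau}). For real $t$ the space $g_tH_-=\{h-B_th\}$ is isotropic, so $B_t$ is self-adjoint with respect to the duality. The annihilator of $W$ is the graph of the adjoint of $A$, and therefore has tau-function $\overline{\tau_W(t)}$.

For real $W$, let $\ind W\le\infty$ be the supremum of the dimensions of the subspaces of $W$ on which $q$ is negative definite. Thus $\ind W=0$ means that $q\ge0$ on $W$.

\section{The number of real zeros of a tau-function}
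Let $J=\{i\kappa\mid\kappa\in\mathbb{R},\ |\kappa|>R\}$, and put
\[
(f,f')_J=\frac1{2\pi}\int_{|\kappa|>R}f(i\kappa)\overline{f'(i\kappa)}\,d\kappa .
\]
For $p,p'\in H_+$ and $h,h'\in H_-$, Cauchy's theorem gives
\begin{equation}
\label{qpm}
q(p,p')=\frac1{2\pi}\int_{-R}^Rp(i\kappa)\overline{p'(i\kappa)}\,d\kappa,\qquad q(h,h')=-(h,h')_J .
\end{equation}
In particular, the restriction $H_-\to L^2(J)$ is bounded.

Let ${\cal P}_\pm$ consist of the functions in the Hardy space of the half-plane $\pm\Re z>0$ which extend holomorphically to a neighbourhood of the disc $|z|\le R$. We use the Hardy norm $\|p\|^2=\frac1{2\pi}\int_{\mathbb{R}}|p(i\kappa)|^2d\kappa$.

Suppose that $W$ is real and is the graph of $A$. Since $W$ is isotropic, the form
\[
\alpha(p,p')=-[Ap,p'],\qquad p,p'\in H_+,
\]
is Hermitian. Conversely, every Hermitian Hilbert--Schmidt form $\alpha$ on $H_+$ comes from a real $W$.

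\begin{proposition}
\label{identity}
Let $p=p^++p^-$ with $p^\pm\in{\cal P}_\pm$, and let $f=p+Ap$. Then
\begin{equation}
\label{key}
q(f,f)+(f,f)_J=\Big(\|p^+\|^2-\alpha(p^+,p^+)\Big)+\Big(\|p^-\|^2+\alpha(p^-,p^-)\Big).
\end{equation}
\end{proposition}
\pf Let $h=Ap$. The function $(p^-)^\dagger$ lies in the Hardy space of the right half-plane. Closing the contour $J\cup S_+$ at infinity on the right, we get
\[
\frac1{2\pi i}\int_{S_+}h\,(p^-)^\dagger dz=-(h,p^-)_J .
\]
The left-hand side equals $q(h,p^-)+\frac12[h,p^-]$. The same argument applies to $p^+$ and $S_-$, and we find that
\[
q(h,p^\pm)+(h,p^\pm)_J=\pm\tfrac12[h,p^\pm].
\]
By (\ref{qpm}), $q(h,h)+(h,h)_J=0$ and $q(p,p)+(p,p)_J=\|p^+\|^2+\|p^-\|^2$. Hence the left-hand side of (\ref{key}) is
\[
\|p^+\|^2+\|p^-\|^2-\Re\,\alpha(p^++p^-,p^+-p^-).
\]
The mixed terms in $\alpha$ are purely imaginary, and (\ref{key}) follows. \qed

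Next we relate $\alpha$ to the zeros of $\tau_W$. For $\varphi\in L^2(\mathbb{R})$ with compact support and $h\in H_-$, put
\[
\hat\varphi(z)=\int\varphi(s)e^{sz}ds,\qquad \check h(s)=[h,e^{sz}],\qquad F(s,s')=\alpha(e^{s'z},e^{sz}).
\]
The kernel $F$ is continuous and Hermitian, and we denote the corresponding integral operator by the same letter. Then $\alpha(\hat\varphi,\hat\varphi)=\int F\varphi\cdot\overline\varphi\,ds$, and $\check h=-F\varphi$ if $h=A\hat\varphi$.

For real $x$ we have
\begin{equation}
\label{Vx}
e^{xz}H_-=\Big\{h+\int_0^x\check h(s)e^{sz}ds\ \Big|\ h\in H_-\Big\}.
\end{equation}
Indeed, for $h=(e^{xz}z^{-n})_-$ we have $\check h(s)=(x-s)^{n-1}/(n-1)!$, and the integral in (\ref{Vx}) equals $(e^{xz}z^{-n})_+$ by Taylor's formula. It remains to note that $k\mapsto(e^{xz}k)_-$ is an automorphism of $H_-$.

An element of (\ref{Vx}) lies in $W$ exactly when $h=A\hat\varphi$, where $\varphi={\rm sgn}(x)\check h$ between $0$ and $x$, and $\varphi=0$ elsewhere. Together with (\ref{mult}) this gives
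\begin{equation}
\label{conj}
\mult_{xe_1}\tau_W=
\begin{cases}
\dim\ker\,(1+F)|_{L^2(0,x)}&\mbox{if }x>0,\\
\dim\ker\,(1-F)|_{L^2(x,0)}&\mbox{if }x<0.
\end{cases}
\end{equation}
We can now prove the following

\begin{theorem}
\label{main}
Let $W\in\Gr$ be real.\\
(a) For every real $t$,
\[
\sum_{x\in\mathbb{R}}\mult_{t+xe_1}\tau_W=\ind W .
\]
(b) The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\tau_W$ has no zero on some real line $t+\mathbb{R}e_1$;
\item[(ii)] $\tau_W(t)\ne0$ for all real $t$;
\item[(iii)] $q\ge0$ on $W$;
\item[(iv)] $W\cap H_-=0$, and
\begin{equation}
\label{convex}
\alpha(p,p)\le\|p\|^2\ \mbox{ for }p\in{\cal P}_+,\qquad \alpha(p,p)\ge-\|p\|^2\ \mbox{ for }p\in{\cal P}_- .
\end{equation}
\end{enumerate}
\end{theorem}
\pf (a) For real $t$ the space $g_t^{-1}W$ is real and has the same index as $W$. Thus we may assume that $t=0$ and, after a shift in $x$, that $W\cap H_-=0$. For compactly supported $\varphi\in L^2(\mathbb{R})$ let $f=\hat\varphi+A\hat\varphi$, and put
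\[
Q(\varphi)=q(f,f)+(f,f)_J .
\]
We compute the negative index of $Q$ in two ways.

The parts of $\varphi$ on the positive and negative half-lines have their transforms in ${\cal P}_-$ and ${\cal P}_+$ respectively, with the same norms. By Proposition \ref{identity}, $Q$ is the direct sum of the form $1+F$ on the positive half-line and the form $1-F$ on the negative half-line.

Let $\mu_1(x)\le\mu_2(x)\le\cdots$ be the min-max values of $1+F$ on $L^2(0,x)$. They are continuous and nonincreasing in $x$, and tend to $1$ as $x\to0$. By (\ref{conj}) none of them vanishes on an interval, since the zeros of $\tau_W(xe_1)$ are isolated. Hence each $\mu_j$ which is negative at $x=T$ vanishes at exactly one point of $(0,T)$, and the others do not vanish there. So the negative index of $1+F$ on $L^2(0,T)$ is $\sum_{0<x<T}\mult_{xe_1}\tau_W$. The negative half-line is treated in the same way. Letting $T\to\infty$, we see that the negative index of $Q$ is $\sum_{x\in\mathbb{R}}\mult_{xe_1}\tau_W$.

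On the other hand, $Q$ is the pull-back of the bounded form $q\oplus(\,,)_J$ on $W\oplus L^2(J)$ under the map $\varphi\mapsto(f,f|_J)$. The negative index of $q\oplus(\,,)_J$ is $\ind W$, so it suffices to show that this map has dense image. Now $(p,\eta)\mapsto(p+Ap,\ \eta+(Ap)|_J)$ is an isomorphism from $H_+\oplus L^2(J)$ onto $W\oplus L^2(J)$. We must therefore show that the pairs $(\hat\varphi|_S,\hat\varphi|_J)$ are dense in $H_+\oplus L^2(J)$.

Suppose that $h\in H_-$ and $\eta\in L^2(J)$ satisfy $[h,\hat\varphi]+(\eta,\hat\varphi)_J=0$ for all $\varphi$. Then, for almost all real $s$,
\[
\check h(s)=-\frac1{2\pi}\int_{|\kappa|>R}\eta(i\kappa)e^{-is\kappa}d\kappa .
\]
Thus $\check h\in L^2(\mathbb{R})$. Since $\check h$ is entire of exponential type at most $R$, its Fourier transform is supported in $[-R,R]$, by the Paley--Wiener theorem. Hence $\eta=0$ and $h=0$, which proves (a).

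(b) The first three conditions are equivalent by (a). They imply (iv) by (\ref{mult}) and (\ref{key}). Finally, (iv) gives $Q\ge0$, hence $\ind W=0$. \qed

We call $W$ and $\tau_W$ {\it nonsingular} if $W$ is real and these conditions hold. Condition (iv) shows that the nonsingular points of $\Gr$ form a closed convex set in the coordinate $\alpha$. So any average of the forms $\alpha$ of nonsingular solutions gives again a global smooth solution of (\ref{KP1}).

Consider now the polynomial tau-functions. The Schubert cell $C_\lambda$ consists of those whose part of highest weight is a multiple of $s_\lambda$. The corresponding $W$ satisfies $z^nH_+\subset W\subset z^{-n}H_+$ for some $n$, and $W\cap H_+$ has codimension $d(\lambda)$ in $W$.

\begin{theorem}
\label{cells}
A real polynomial tau-function in $C_\lambda$ has exactly $d(\lambda)$ zeros, counted with the weights $\mult$, on every real line parallel to the $x$-axis.
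\end{theorem}
\pf By (\ref{qpm}), $q\ge0$ on $W\cap H_+$, so $\ind W\le d=d(\lambda)$. Choose Laurent polynomials $f_j=z^{-n_j}+\cdots\in W$, $1\le j\le d$, with distinct pole orders $n_j>0$ at the origin. We may take $R$ arbitrarily small without changing $\tau_W$. As $R\to0$, the matrix $R^{n_j+n_k-1}q(f_j,f_k)$ tends to the matrix of $q$ on the $z^{-n_j}$ for radius $1$, which is negative definite by (\ref{qpm}). Hence $\ind W=d$. \qed

\begin{example}
{\rm The polynomial $s_\lambda$ is real when $\lambda$ is self-conjugate. For instance, $s_{(2,2)}=x^4/12-y^2-xt_3$ has two real zeros, except for $y=t_3=0$, when it has one zero of weight $2$. For $\lambda=(n,n-1,\ldots,1)$ we have $d(\lambda)=\lfloor (n+1)/2\rfloor$. This is the number found in \cite{R} for the real roots of the Yablonskii--Vorob'ev polynomials, which are specializations of these $s_\lambda$.}
\end{example}

\section{Nonsingular algebro-geometric tau-functions}
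Let $X$ be a compact Riemann surface, and let $z^{-1}$ be a local parameter at $P\in X$ which identifies a closed disc $D\subset X$ with $|z|\ge R$. Denote by ${\cal O}$ the ring of meromorphic functions on $X$ with no poles outside $P$.

Suppose that the dense subspace $W_0\subset W$ of elements of finite order at $P$ is a module over a subring ${\cal A}$ of finite codimension in ${\cal O}$, and that the ratio of any two nonzero elements of $W_0$ extends to a meromorphic function on $X$. These are the points of $\Gr$ which Krichever's construction attaches to the torsion-free sheaves of rank one on irreducible curves with normalization $X$ and arbitrary singularities (\cite{SW}, \S6). The ring ${\cal A}$ contains a nonzero ideal ${\cal I}$ of ${\cal O}$. Increasing $R$, we assume that ${\cal I}$ has no zeros in $D$.

Let $W$ be real. For $b\in{\cal A}$ we have $[b^\dagger W,W]=[W,bW]=0$, so $b^\dagger W\subset W$ and $b^\dagger$ is a meromorphic function on $X$. Hence $z\mapsto-\bar z$ extends to an antiholomorphic involution $\sigma$ of $X$, and $b^\dagger=\overline{b\circ\sigma}$. For $f\in W_0$ put
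\[
\omega_f=\frac1{2\pi i}ff^\dagger dz .
\]
Since $[bf,f]=0$, we have $\Res_P(b\,\omega_f)=0$ for all $b\in{\cal I}$. By Serre duality, $\omega_f$ extends to a meromorphic differential on $X$, and $b\,\omega_f$ has no poles outside $P$ for $b\in{\cal I}$. Also
\[
\sigma^*\omega_f=\overline{\omega_f},\qquad q(f,f)=\int_{S_+}\omega_f .
\]

We use two classical results. First, $X$ is cut into two connected halves $X_\pm$, interchanged by $\sigma$, by a union $\Gamma$ of disjoint $\sigma$-invariant loops. It consists of all the curves fixed by $\sigma$ and, if these do not separate $X$, of some loops without fixed points \cite{N}. We choose the latter disjoint from $D$. We let $X_+$ be the half containing the part $\Re z>0$ of $D$, and orient $\Gamma$ as the boundary of $X_-$.

Second, the set $\Gamma_0=\Gamma\setminus{\rm int}\,D$ has connected complement in $X$. So, by the theorems of Runge and Mergelyan for Riemann surfaces \cite{B}, every continuous function on $\Gamma_0$ is a uniform limit of elements of ${\cal O}$.

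\begin{theorem}
\label{curves}
A real $W$ as above is nonsingular if and only if the following conditions hold:
\begin{enumerate}
\item[(i)] the fixed curves of $\sigma$ separate $X$;
\item[(ii)] for every $f\in W_0$, the differential $\omega_f$ is regular and nonnegative on $\Gamma\setminus\{P\}$;
\item[(iii)] for every $f\in W_0$, the sum of the residues of $ff^\dagger dz$ in $X_+$ is nonnegative.
\end{enumerate}
\end{theorem}
\pf If $\omega_f$ has no poles on $\Gamma_0$, then the residue theorem on $X_+\setminus D$ gives
\begin{equation}
\label{stokes}
q(f,f)=\int_{\Gamma_0}\omega_f+\sum_{X_+}\Res\,ff^\dagger dz .
\end{equation}
So the three conditions imply that $q\ge0$ on $W_0$, hence on $W$.

Conversely, let $q\ge0$ on $W$, and fix nonzero $f\in W_0$ and $c\in{\cal I}$. If $m=1+cb$ with $b\in{\cal O}$, then $mf\in W_0$, and $(mm^\dagger-1)\omega_f$ has no poles outside $P$. Therefore $q(mf,mf)\ge0$ reads
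\begin{equation}
\label{test}
q(f,f)+\int_{\Gamma_0}\big(m\cdot\overline{m\circ\sigma}-1\big)\,\omega_f\ge0 .
\end{equation}
The integral is continuous in $b$ for the uniform norm on $\Gamma_0$. Hence (\ref{test}) holds for every continuous $m$ on $\Gamma_0$ which equals $1$ near the zeros of $c$.

Suppose that $\Gamma$ contains a loop without fixed points. Take a short arc $I$ of it, such that $I$ and $\sigma I$ are disjoint and contain no zeros of $c$. Put $m=1+Nm_1$, with $m_1$ supported in $I\cup\sigma I$. The coefficient of $N^2$ in (\ref{test}) is $2\Re\int_Im_1\cdot\overline{m_1\circ\sigma}\,\omega_f$. It can be made negative, because the values of $m_1$ on $I$ and $\sigma I$ are independent. For large $N$ this contradicts (\ref{test}), and (i) follows.

Now $\sigma$ fixes $\Gamma$ pointwise, and the integrand in (\ref{test}) is $(|m|^2-1)\omega_f$. Taking $m$ large on a short arc, we find that $\omega_f\ge0$ on $\Gamma_0$ outside its poles. On $\Gamma\cap D$ this is automatic. Finally, take $0\le m\le1$, supported in smaller and smaller neighbourhoods of the zeros of $c$. By monotone convergence, $\int_{\Gamma_0}\omega_f\le q(f,f)$. Thus $\omega_f$ has no poles on $\Gamma_0$, which proves (ii), and then (\ref{stokes}) gives (iii). \qed

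If the curve is smooth, then ${\cal I}={\cal O}$ and condition (iii) is empty. What remains is a separating curve with a differential which is nonnegative on its real part, as in \cite{DN}.

\section{Nonsingular soliton and rational solutions}
Let $\Gr^{\rm rat}$ consist of the $W$ such that $bH_+\subset W\subset b^{-1}H_+$ for some polynomial $b$ with zeros in $|z|<R$. This is the case $X=\mathbb{P}^1$ of the previous section. It contains the solitons, the polynomial tau-functions and all their mixtures.

Let $V$ be a finite-dimensional space of rational functions which vanish at $\infty$ and have their poles in the half-disc $|z|<R$, $\Re z>0$. For $v,v'\in V$, $f\in H_++V$ and real $t$, put
\[
\langle v,f\rangle=\sum_{\Re z>0}\Res\, vf^\dagger dz,\qquad
\tilde v(t)=\sum\Res\, v(z)e^{-\xi(t,z)}dz,
\]
\[
G_t(v,v')=\int_0^\infty\tilde v(t+se_1)\,\overline{\tilde v'(t+se_1)}\,ds .
\]
The form $G_t$ is positive definite. From $(z-w)^{-1}=-\int_0^\infty e^{s(z-w)}ds$ we get
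\[
(g_t^{-1}v')_-(z)=-\int_0^\infty e^{sz}\,\tilde v'(t+se_1)\,ds\qquad(\Re z<0),
\]
and hence
\begin{equation}
\label{gram}
\langle v,\,g_t(g_t^{-1}v')_-\rangle=-G_t(v,v').
\end{equation}
In particular $\langle v,v'\rangle=-G_0(v,v')$.

For a Hermitian form $C\ge0$ on $V$, define
\[
W(V,C)=\{p+v\mid p\in H_+,\ v\in V,\ \langle v',p+v\rangle=C(v',v)\ \mbox{for all }v'\in V\}.
\]
This is the graph of the operator $A:H_+\to V$ determined by
\begin{equation}
\label{AV}
(C+G_0)(v',Ap)=[v',p],\qquad v'\in V .
\end{equation}
It is real, since $\alpha(p,p')=-(C+G_0)(Ap,Ap')$ is Hermitian. We have $B_tv=v-g_t(g_t^{-1}v)_-$, so (\ref{gram}) and (\ref{AV}) give
\[
(C+G_0)(v',\,v+AB_tv)=(C+G_t)(v',v).
\]
By (\ref{tau}), for real $t$ we thus obtain
\begin{equation}
\label{det}
\tau_{W(V,C)}(t)=\frac{\det(C+G_t)}{\det(C+G_0)}>0 .
\end{equation}

\begin{proposition}
\label{rat}
The nonsingular points of $\Gr^{\rm rat}$ are the spaces $\gamma^{-1}W(V,C)$ with $C\ge0$, where $\gamma$ is a finite product of factors $(z+\bar a)/(z-a)$, $\Re a>0$, $|a|<R$. Their tau-functions are given by (\ref{det}), up to the exponential of a linear form.
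\end{proposition}
\pf These spaces are nonsingular, since $\gamma\gamma^\dagger=1$. Conversely, let $W$ be nonsingular. By Theorem \ref{curves}(ii), its elements have no poles on the imaginary axis. Multiplying by a suitable $\gamma$, we may assume that all their poles lie in $\Re z>0$. Put $V=\{f_-\mid f\in W\}$. For $f,f'\in W$ consider
\[
\langle f_-,f'\rangle=\sum_{\Re z>0}\Res\,ff'^\dagger dz .
\]
This form is Hermitian, because the sum of all the residues is $[f,f']=0$. It depends on $f$ only through $f_-$, and hence on $f'$ only through $f'_-$. So it defines a form $C$ on $V$, and $C\ge0$ by Theorem \ref{curves}(iii). By construction $W\subset W(V,C)$. Both spaces are graphs over $H_+$, so they are equal. \qed

We now turn to the rational solutions of the equation (\ref{KP1}) itself. A point of $\Gr^{\rm rat}$ is called {\it adelic} if it is cut out by linear conditions, each of which involves the Laurent expansion at one point only. By the theorems of Krichever \cite{Kr} and Wilson \cite{W}, every solution of the KP equation which is rational in $x,y,t_3$ and vanishes as $x\to\infty$ comes from a unique adelic $W$ such that $\tau_W$ is a monic polynomial in $x$.

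Define $s_n(t)$ by $e^{\xi(t,z)}=\sum_n s_n(t)z^n$, and define the times $t^{(a)}$ at a point $a$ by
\[
\xi(t,a+\zeta)=\xi(t,a)-\xi(t^{(a)},\zeta).
\]

\begin{theorem}
\label{lumps}
Let $u$ be a real solution of (\ref{KP1}) which is rational in $x,y,t_3$ and vanishes as $x\to\infty$. Suppose that $u$ has no real pole in $x$ for one real value of $(y,t_3)$. Then $u=2\partial_x^2\log\tau$, where
\begin{equation}
\label{lump}
\tau=\det\left(\int_x^\infty\phi_j\,\overline{\phi_k}\,dx\right)_{1\le j,k\le m},\qquad
\phi_j=e^{-\xi(t,a_j)}\,s_{n_j}\big(t^{(a_j)}+c_j\big).
\end{equation}
Here $t=(x,iy,t_3,0,\ldots)$, $\Re a_j>0$, $n_j\ge0$, the pairs $(a_j,n_j)$ are distinct, and the $c_j=(c_{1j},c_{2j},\ldots)$ are complex constants. Conversely, each function (\ref{lump}) gives a real rational solution which vanishes as $x\to\infty$ and is nonsingular for all real $x,y,t_3$.
\end{theorem}
\pf Let $W$ be the adelic point of $u$. Its annihilator is adelic and corresponds to $\bar u=u$, so $W$ is real by uniqueness. By Theorem \ref{main} it is nonsingular, and $\gamma W=W(V,C)$ by Proposition \ref{rat}. This space is again adelic.

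Let $f\in W(V,C)$, and let $a$ be a pole of $f$. By the Chinese remainder theorem, $W(V,C)$ contains a function $f'$ whose only pole is $a$, with the same principal part as $f$, and which vanishes to high order at the mirror images $-\bar b$ of all the poles $b$ of $V$. Then $C(v,f'_-)=\langle v,f'\rangle=0$ for all $v\in V$. It follows that $C=0$, and that $V$ is spanned by functions with a single pole.

Choose a basis $v_j$ of such functions, with distinct pole orders $n_j+1$ at each point $a_j$, and with leading coefficients $1$. There are constants $c_j$ such that
\[
v_j=\sum_{l=0}^{n_j}s_l(c_j)(z-a_j)^{l-n_j-1}.
\]
Then $\tilde v_j=\phi_j$, and (\ref{det}) becomes (\ref{lump}). Conversely, (\ref{lump}) is a case of (\ref{det}), and it is a polynomial times the exponential of a linear form. \qed

The data $(n_j,c_j)$ belonging to one point $a$ are the same as those which describe a polynomial KP tau-function in \cite{KL1}. Thus a lump is given by finitely many polynomial tau-functions, placed at points of the right half-plane.

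\begin{example}
{\rm For $m=1$ and $n_1=1$, formula (\ref{lump}) gives, up to an exponential factor and a change of the constant,
\[
\tau=|x+2iay+3a^2t_3+c|^2+\frac1{4(\Re a)^2},
\]
which is the lump of \cite{MZ}. In (\ref{det}), the choice $V=\mathbb{C}(z-a)^{-1}$ with $C>0$ gives a line soliton. If $C=0$ and $V$ is spanned by one function with two simple poles, we get a lump chain of \cite{LGZZ}.}
\end{example}

\section{Approximation by polynomial tau-functions}
Fix a number $a>0$. We show that the lumps with the single spectral point $a$ already determine all nonsingular solutions.

\begin{theorem}
\label{dense}
Every nonsingular tau-function is a limit, locally uniformly in any finite set of variables, of nonsingular tau-functions which are polynomials times exponentials of linear forms. The corresponding solution of (\ref{KP1}) is a locally uniform limit of lumps (\ref{lump}) with $a_1=\cdots=a_m=a$.
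\end{theorem}
\pf Let $W$ be nonsingular, defined on a circle of radius $R_0$, and let $\alpha_W$ be its form. We work on a circle of radius $R>\max(R_0,2a)$. By (\ref{tau}), convergence of forms $\alpha$ in the Hilbert--Schmidt norm implies the required convergence of tau-functions. We first approximate $W$ by nonsingular points of $\Gr^{\rm rat}$ with poles only at $\pm a$ (Steps 1--3), and then approximate these by lumps (Step 4).

{\it Step 1.} Apply the Gram--Schmidt process to the functionals $p\mapsto p^{(j)}(\pm a)$, $j\ge0$, in the dual of the Hardy space of $\pm\Re z>0$. We get an orthonormal basis $\ell_1^\pm,\ell_2^\pm,\ldots$ of this dual. Let ${\cal L}^\pm$ be its linear span, and let ${\cal L}={\cal L}^+\oplus{\cal L}^-$. Write $\ell(p)\in\mathbb{C}^{2n}$ for the vector of all $\ell^\pm_j(p)$ with $j\le n$, and $\Pi^\pm$ for the two coordinate projections of $\mathbb{C}^{2n}$.

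Let ${\cal K}$ be the set of all forms
\[
\alpha(p,p')=\ell(p')^*M\ell(p),\qquad -\Pi^-\le M\le\Pi^+,\quad n\ge1 .
\]
It is convex. By Bessel's inequality its elements satisfy (\ref{convex}), so they define nonsingular points of $\Gr^{\rm rat}$, with poles only at $\pm a$. We claim that $\alpha_W$ lies in the closure of ${\cal K}$.

A continuous linear functional on Hermitian Hilbert--Schmidt forms can be written as $\Phi(\alpha)=\sum_j\epsilon_j\alpha(p_j,p_j)$, where $\epsilon_j=\pm1$ and the $p_j\in H_+$ are orthogonal and bounded in norm. By the Hahn--Banach theorem, it suffices to prove that $\Phi\le\mu$ on ${\cal K}$ implies $\Phi(\alpha_W)\le\mu$. Put
\[
E(z,w)=\sum_j\epsilon_jp_j(z)\overline{p_j(w)},\qquad E_n=\sum_j\epsilon_j\,\ell(p_j)\ell(p_j)^* .
\]
The kernel $E$ is holomorphic in $z$ and $\bar w$ on the disc $\Delta=\{|z|<R\}$. It defines a bounded Hermitian form on the dual of $H_+$, in particular a form on ${\cal L}$, with matrices $E_n$.

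Write $E_n=E_n^+-E_n^-$ for the decomposition into positive and negative parts. Take $M=\Pi-\Pi^-$, where $\Pi$ is the projection onto the range of $E_n^+$. Then
\[
\mu\ge\tr(ME_n)=\tr(\Pi^+E_n^+)+\tr(\Pi^-E_n^-).
\]
It follows that each diagonal entry of $E_n^\pm$, and hence each entry, stays bounded as $n\to\infty$. Passing to a subsequence, we obtain positive semidefinite forms $T^\pm$ on ${\cal L}$ such that
\begin{equation}
\label{trace}
E=T^+-T^-,\qquad \sum_jT^+(\ell_j^+,\ell_j^+)+\sum_jT^-(\ell_j^-,\ell_j^-)\le\mu .
\end{equation}

{\it Step 2.} Let ${\cal H}^\pm$ be the Hilbert space with reproducing kernel $T^\pm$. Its elements are linear functions on ${\cal L}$, that is, pairs of formal Taylor series at $a$ and $-a$. A unit vector $f\in{\cal H}^+$ satisfies $|\ell(f)|^2\le T^+(\ell,\ell)$ for $\ell\in{\cal L}$.

By (\ref{trace}), the series of $f$ at $a$ is that of a Hardy function on the right half-plane. Since $T^+=T^-+E$ on ${\cal L}^-$, its series at $-a$ is that of the sum of a Hardy function on the left half-plane and an element of $H_+$. The norms of these three functions are bounded independently of $f$. The space ${\cal H}^-$ is treated symmetrically. Thus ${\cal H}^\pm$ consist of holomorphic functions on $\Omega=\{z\in\Delta\mid\Re z\ne0\}$, and on compact subsets of $\Delta$
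\begin{equation}
\label{growth}
|f(z)|\le{\rm const}\cdot\|f\|_{{\cal H}^\pm}\,|\Re z|^{-1/2}.
\end{equation}
Moreover, $T^+(z,w)-T^-(z,w)=E(z,w)$ on $\Omega\times\Omega$.

{\it Step 3.} We remove the jumps across the imaginary axis. For $\chi\in C_c^\infty(\Delta)$, the functional $f\mapsto\int_\Delta f\,\bar\partial\chi$, taken with respect to area, is bounded on ${\cal H}^\pm$ by (\ref{growth}). It is represented by the function
\[
k^\pm_\chi(w)=\int_\Delta T^\pm(w,z)\,\overline{\bar\partial\chi(z)}.
\]
Since $E(w,z)$ is antiholomorphic in $z\in\Delta$, we have $k_\chi^+=k_\chi^-$. The scalar product of $k_\chi$ and $k_{\chi'}$ is $\int_\Delta k_\chi\,\bar\partial\chi'$ in both spaces. Hence the closed spans of the $k_\chi$ in ${\cal H}^+$ and in ${\cal H}^-$ have the same reproducing kernel, which cancels in $T^+-T^-$.

By Weyl's lemma, the orthogonal complements of these spans consist of functions holomorphic in all of $\Delta$. Choose orthonormal bases $f_j^\pm$ in them. Then
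\[
E(z,w)=\sum_jf_j^+(z)\overline{f_j^+(w)}-\sum_jf_j^-(z)\overline{f_j^-(w)} .
\]
The series converge locally uniformly on $\Delta\times\Delta$. Indeed, the square roots of the partial sums of $\sum_j|f_j^\pm|^2$ are subharmonic, and by (\ref{growth}) they have a common locally integrable majorant.

Each $f_j^\pm$ belongs to the space ${\cal P}_\pm$ for the radius $R_0$, and its Hardy norm satisfies $\|f_j^\pm\|^2=\sum_k|\ell_k^\pm(f_j^\pm)|^2$. So (\ref{trace}) gives $\sum_j\|f_j^+\|^2+\sum_j\|f_j^-\|^2\le\mu$. Since $R_0<R$, the number $\Phi(\alpha_W)$ is a double contour integral of $E$ against a fixed kernel, over a circle inside $\Delta$. We may integrate term by term, and (\ref{convex}) yields
\[
\Phi(\alpha_W)=\sum_j\alpha_W(f_j^+,f_j^+)-\sum_j\alpha_W(f_j^-,f_j^-)\le\mu .
\]
This proves the claim of Step 1.

{\it Step 4.} By the proof of Proposition \ref{rat}, a point defined by an element of ${\cal K}$ is $\gamma^{-1}W(V,C)$, where the functions in $V$ have poles only at $a$. Let $v_1,\ldots,v_m$ be a basis of $V$, and write the matrix of $C$ as $bb^*$ with $b=(b_{jk})$.

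Put $\varepsilon_n=\nu_n(z-a)^{-n-1}$, where $\nu_n>0$ is chosen so that $G_0(\varepsilon_n,\varepsilon_n)=1$. Then
\[
\tilde\varepsilon_n(se_1)=\nu_n\frac{(-s)^n}{n!}e^{-as},\qquad
\nu_n^2=\frac{n!^2\,(2a)^{2n+1}}{(2n)!}=O\big(n^{1/2}a^{2n}\big).
\]
As $R>2a$, we have $\varepsilon_n\to0$ in $H_-$. Also, the functions $\tilde\varepsilon_n(se_1)$ tend weakly to $0$ in $L^2(0,\infty)$.

Let $V'$ be spanned by the functions $v_j'=v_j+\sum_kb_{jk}\varepsilon_{n_k}$, where $n_1\ll n_2\ll\cdots\ll n_m$ are large. Then $v_j'$ is arbitrarily close to $v_j$ in $H_-$, and $G_0(v_j',v_k')$ is arbitrarily close to $(C+G_0)(v_j,v_k)$. By (\ref{AV}), the operator $A$ of $W(V',0)$ is arbitrarily close to that of $W(V,C)$ in the Hilbert--Schmidt norm. The tau-function of $W(V',0)$ has the form (\ref{lump}) with all $a_j=a$, and $\gamma^{-1}$ only contributes the exponential of a linear form. Since $\tau_W$ has no real zeros, the solutions $u$ converge as well. \qed

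Since the nonsingular points form a closed subset of $\Gr$, Theorem \ref{dense} identifies the nonsingular solutions with the closure of the lumps. It is a counterpart for KP-I of Marchenko's description \cite{M} of the closure of the KdV solitons.

\begin{thebibliography}{99}
\bibitem{ACTV} M. J. Ablowitz, S. Chakravarty, A. D. Trubatch and J. Villarroel, A novel class of solutions of the non-stationary Schr\"odinger and the Kadomtsev--Petviashvili I equations, Phys. Lett. A 267 (2000), 132--146.
\bibitem{B} E. Bishop, Subalgebras of functions on a Riemann surface, Pacific J. Math. 8 (1958), 29--50.
\bibitem{CZ} S. Chakravarty and M. Zowada, Classification of KPI lumps, J. Phys. A 55 (2022), 215701.
\bibitem{DMKM} B. A. Dubrovin, T. M. Malanyuk, I. M. Krichever and V. G. Makhan'kov, Exact solutions of the time-dependent Schr\"odinger equation with self-consistent potentials, Soviet J. Particles and Nuclei 19 (1988), 252--269.
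\bibitem{DN} B. A. Dubrovin and S. M. Natanzon, Real theta-function solutions of the Kadomtsev--Petviashvili equation, Izv. Akad. Nauk SSSR Ser. Mat. 52 (1988), 267--286.
\bibitem{GN} P. G. Grinevich and S. P. Novikov, Singular soliton operators and indefinite metrics, Bull. Braz. Math. Soc. 44 (2013), 809--840.
\bibitem{KL1} V. G. Kac and J. W. van de Leur, Equivalence of formulations of the MKP hierarchy and its polynomial tau-functions, Jpn. J. Math. 13 (2018), 235--271.
\bibitem{KL2} V. G. Kac and J. W. van de Leur, Polynomial tau-functions of BKP and DKP hierarchies, J. Math. Phys. 60 (2019), 071702.
\bibitem{KW} Y. Kodama and L. Williams, The Deodhar decomposition of the Grassmannian and the regularity problem for KP solitons, Adv. Math. 244 (2013), 979--1032.
\bibitem{Ko} S. Kotani, KdV flow on generalized reflectionless potentials, J. Math. Phys. Anal. Geom. 4 (2008), 490--528.
\bibitem{Kr} I. M. Krichever, Rational solutions of the Kadomtsev--Petviashvili equation and integrable systems of $N$ particles on a line, Funct. Anal. Appl. 12 (1978), 59--61.
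\bibitem{LGZZ} C. Lester, A. Gelash, D. Zakharov and V. Zakharov, Lump chains in the KP-I equation, Stud. Appl. Math. 147 (2021), 1425--1442.
\bibitem{LWY} Y. Liu, J. Wei and W. Yang, Uniqueness of lump solution to the KP-I equation, Proc. London Math. Soc. (2024).
\bibitem{MZ} S. V. Manakov, V. E. Zakharov, L. A. Bordag, A. R. Its and V. B. Matveev, Two-dimensional solitons of the Kadomtsev--Petviashvili equation and their interaction, Phys. Lett. A 63 (1977), 205--206.
\bibitem{M} V. A. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in: What is integrability?, Springer, 1991, 273--318.
\bibitem{N} S. M. Natanzon, Moduli of Riemann surfaces, real algebraic curves, and their superanalogs, Amer. Math. Soc., 2004.
\bibitem{P} D. Pelinovsky, Rational solutions of the Kadomtsev--Petviashvili hierarchy and the dynamics of their poles I, J. Math. Phys. 35 (1994), 5820--5830.
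\bibitem{R} P. Roffelsen, On the number of real roots of the Yablonskii--Vorob'ev polynomials, SIGMA 8 (2012), 099.
\bibitem{S} M. Sato, Soliton equations as dynamical systems on infinite dimensional Grassmann manifolds, RIMS K\^oky\^uroku 439 (1981), 30--46.
\bibitem{SW} G. Segal and G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985), 5--65.
\bibitem{W} G. Wilson, Collisions of Calogero--Moser particles and an adelic Grassmannian, Invent. Math. 133 (1998), 1--41.
\end{thebibliography}

\end{document}
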